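# Normal form of holomorphic vector fields with an invariant torus beyond Brjuno's ω condition

Claude

*Autonomous unpublished manuscript*

**Résumé.** Près d'un tore invariant, la condition $A$ de Brjuno entraîne la normalisation analytique sous une hypothèse arithmétique qui tient compte de la direction des petits diviseurs. Une réciproque partielle est établie en toute dimension.

**Abstract.** A holomorphic vector field satisfying Brjuno's $A$ condition near an invariant torus is shown to be analytically normalizable under an arithmetical condition (W), which takes into account the directions of the small divisors. Resonances are allowed. Condition (W) follows from Brjuno's $\omega$ condition, and is strictly weaker in dimension at least three. For non resonant logarithmic vector fields, (W) is also necessary, in every dimension, provided the second minimum of the small divisors satisfies Brjuno's condition. Finally, two spectra whose small divisors have the same size can behave in opposite ways.

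## 1. Introduction

We study the convergence of normalizing transformations for the system

$$\dot X=\omega+f(X,Y),\qquad \dot Y=\Lambda Y+g(X,Y),\qquad X\in\mathbb T^d,\ Y\in\mathbb C^n. \tag{1}$$

Here $d\ge0$, $n\geq 1$, $\omega\in\mathbb R^d$ and $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. The terms $f=O(Y)$ and $g=O(Y^2)$ are holomorphic near $\mathbb T^d\times\{0\}$. The case $d=0$ is that of a fixed point. We write $F=S+R$ for the vector field, with

$$S=\sum_j\omega_j\partial_{X_j}+\sum_j\lambda_jY_j\partial_{Y_j}.$$

A normal form is a vector field commuting with $S$. We call $F$ *logarithmic* if it is tangent to all the hyperplanes $Y_j=0$, which is automatic when $n=1$.

At a fixed point, Siegel [13] proved analytic linearization under a diophantine condition. Brjuno [4] replaced it by his $\omega$ condition, and handled resonances under an algebraic condition $A$ on the formal normal form; see [14] and [11] for extensions. Near a torus, the non resonant case is due to Aurouet [3]. Chavaudret [6] proved the statement proposed in [5]: if the formal normal form is $aS$, and conditions $\gamma$ and $\omega$ hold, then a small perturbation is analytically normalizable.

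In dimension two the $\omega$ condition is optimal, by Yoccoz [15] and Pérez-Marco–Yoccoz [12]. In higher dimension the optimal condition is an open problem [1, 7]. For diffeomorphisms of a torus close to a non resonant rotation, Argentieri and Corsi [2] found a sufficient condition weaker than Brjuno's, by letting the loss of analyticity depend on the direction.

Our condition rests on the same principle. Let $\mathcal R_k$ be the set of Fourier–Taylor indices whose divisor is nonzero and at most $e^{-2^k}$ in modulus. Such an index forces one to cut a cap off the domain of analyticity, in its own direction only, and the depths of caps in different directions need not add up. Roughly, a sequence of sets of indices is *light* if the successive cuts leave a neighborhood of the torus. Condition (W) says that $(\mathcal R_k)$ is light. The precise definitions are in Sections 2 and 3.

**Theorem 1.** *Assume (W). If $F$ has a formal normal form $aS+b\bar S$ (condition $A$), then $F$ is holomorphically conjugate, near $\mathbb T^d\times\{0\}$, to a holomorphic normal form of the same type. If $b=0$, the holomorphic normal form is proportional to $S$. If there is no resonance, every $F$ is holomorphically linearizable. For logarithmic $F$, condition (W) is only needed for the logarithmic indices.*

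**Remark.** Brjuno's $\omega$ condition alone implies (W). No separate $\gamma$ condition and no smallness of $R$ are required.

For the converse, we use the logarithmic indices. Let $m_k$ be the least $m$ such that $\mathcal R_k$ contains two non proportional indices of length at most $m$, with $m_k=\infty$ if there is none. Let $\mathcal R'_k$ be the set of indices in $\mathcal R_k$ of length less than $m_k$.

**Theorem 2.** *Assume that $S$ has no resonance.*

1. *If every logarithmic system (1) is holomorphically linearizable, then $(\mathcal R_k')$ is light.*
2. *Suppose that $(\mathcal R_k\setminus\mathcal R_k')$ is light, which is the case if $\sum_k2^k/m_k<\infty$. Then every logarithmic system (1) is holomorphically linearizable if and only if (W) holds for the logarithmic indices.*

The condition $\sum 2^k/m_k<\infty$ is Brjuno's condition for the second minimum instead of the first. It always holds when $d+n=2$, since then $m_k\ge c\,e^{2^k}$. In higher dimension, it is satisfied by non-Brjuno spectra on both sides of the criterion. Let $\ell^*(m)$ denote the largest value of $\ln^+(1/|\delta|)$ over the nonzero divisors $\delta$ of indices of length at most $m$.

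**Theorem 3.** *Let $d+n\ge3$. There are two non resonant fields $S_+$ and $S_-$, both violating the $\omega$ condition, such that $\ell_+^*(m)-\ell^*_-(m)=O(\sqrt m)$ and:*

- *every system (1) with $S=S_+$ is holomorphically linearizable;*
- *some system (1) with $S=S_-$ is not.*

So the optimal condition cannot be read from the size of the small divisors, up to errors harmless for Brjuno's sum. We do not prove that (W) is necessary without the hypothesis of Theorem 2(2), and we prove no converse in the resonant case.

Theorem 1 is proved by a Newton method. The homological equation is solved as in [4, 14, 6], but the terms are removed according to the size of their divisors, as in the renormalization schemes of [10, 7]. The resonant terms then need a separate argument. The proof of Theorem 2 follows the plan of Yoccoz's inverse renormalization [15], with uniformization replaced by a splitting lemma of the type due to Cartan and Forstnerič [8].

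## 2. Notations and general definitions

### 2.1. Topological setting

Put $N=d+n$, $z=(e^{iX},Y)$, $D_j=z_j\partial_{z_j}$ and $\mu=(i\omega,\lambda_1,\dots,\lambda_n)$. Thus $S=\mu\cdot D$, and we set $\bar S=\bar\mu\cdot D$. For $\alpha=(P,Q)\in\mathbb Z^d\times\mathbb Z^n$, the length $|\alpha|$ is the $\ell^1$ norm, and $\deg\alpha=\sum_jQ_j$. Define

$$\mathcal A_{\log}=\{\alpha:\ \deg\alpha\ge1,\ Q\in\mathbb N^n\},\qquad \mathcal A_{\rm all}=\{\alpha:\ \deg\alpha\ge1,\ Q+e_j\in\mathbb N^n\text{ for some }j\}.$$

A perturbation has an expansion $R=\sum_{\alpha\in\mathcal A}z^\alpha R_\alpha\cdot D$ with $R_\alpha\in\mathbb C^N$. Here and below, $\mathcal A=\mathcal A_{\rm all}$ in general, and $\mathcal A=\mathcal A_{\log}$ when only logarithmic fields are considered. Both classes of fields are Lie algebras. On $\mathcal A$ one has $|\alpha|\le|P|+3\deg\alpha$.

A *weight* is a function $w:\mathcal A\to[0,\infty)$ such that $w(\alpha+\beta)\le w(\alpha)+w(\beta)$ whenever the three indices are in $\mathcal A$. With $|R_\alpha|$ the sup norm, put

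$$\|R\|_{w,\sigma}=\sum_\alpha|R_\alpha|\,e^{w(\alpha)+\sigma|\alpha|}.$$

The same norm is used for functions. Since

$$[z^\alpha a\cdot D,\,z^\beta b\cdot D]=z^{\alpha+\beta}\big(\langle\beta,a\rangle b-\langle\alpha,b\rangle a\big)\cdot D,$$

a bracket costs a factor $1/(e\eta)$ when $\sigma$ decreases by $\eta$. Hence, for $0<\eta\le\sigma$,

$$\|\mathrm{ad}_u^pv\|_{w,\sigma-\eta}\le p!\,\eta^{-p}\,\|u\|_{w,\sigma}^p\|v\|_{w,\sigma}. \tag{2}$$

### 2.2. Formal aspects

Formal vector fields are power series in $Y$ with coefficients holomorphic near $\mathbb T^d$. We write $T^m$ for the truncation to indices of degree at most $m$. All changes of variables are tangent to the identity, that is, of the form $(X+O(Y),\,Y+O(Y^2))$.

The time-one flow $\exp u$ pulls $F$ back to $e^{\mathrm{ad}_u}F$. Up to degree $m$, every change of variables is a product $\exp v_1\circ\dots\circ\exp v_m$, with $v_i$ homogeneous of degree $i$.

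### 2.3. Resonances

The divisor of $\alpha$ is $\delta(\alpha)=\langle\alpha,\mu\rangle$, so that $[S,z^\alpha c\cdot D]=\delta(\alpha)z^\alpha c\cdot D$. The index $\alpha$ is *resonant* if $\delta(\alpha)=0$. A field is resonant if all its indices are. In Theorem 2, "no resonance" refers to $\mathcal A_{\rm all}$. We put $\ell(\alpha)=\ln^+(1/|\delta(\alpha)|)$ for non resonant $\alpha$, and $\ell(\alpha)=0$ otherwise.

Fix $\mathfrak g=\mathbb C\mu$ or $\mathfrak g=\mathbb C\mu+\mathbb C\bar\mu$, according to the case considered in Theorem 1. Then

$$|\langle\alpha,c\rangle|\le C|c|\,|\delta(\alpha)|\qquad(\alpha\in\mathbb Z^N,\ c\in\mathfrak g). \tag{3}$$

A field is of *type $A$* if it is a sum of terms $z^\rho A_\rho\cdot D$ with $\rho\in\mathcal A_{\log}$ resonant and $A_\rho\in\mathfrak g$. *Condition $A$* means that for each $m$, a holomorphic change of variables brings $F$ to the form $S+A$ up to degree $m$, with $A$ of type $A$.

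## 3. Setting and arithmetical conditions

For $k\ge0$, let $\mathcal R_k=\{\alpha\in\mathcal A:\ \ell(\alpha)\ge2^k\}$.

**Definition.** A sequence $(\mathcal S_k)$ of subsets of $\mathcal A$ is *$r$-light* if there are weights $w_k$ and a constant $L$ such that

$$w_0(\alpha)\le r|P|+L\deg\alpha,\qquad w_{k+1}\le w_k-2^k\,\mathbf 1_{\mathcal S_k}\quad(k\ge0).$$

It is *light* if it is $r$-light for every $r>0$.

**Assumption (W).** *The sequence $(\mathcal R_k)$ is light.*

**Remark.** This is an explicit condition on $\mu$. Start from $w_0=r|P|+L\deg\alpha$, and let $w_{k+1}$ be the largest subadditive function below $w_k-2^k\mathbf 1_{\mathcal R_k}$. Then (W) says that for each $r$, some $L$ keeps all the $w_k$ nonnegative.

**Lemma 1.**

(a) *Termwise subsets and finite unions of light sequences are light.*

(b) *Changing finitely many $\mathcal S_k$ does not affect $r$-lightness.*

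(c) *If $\sum_k2^k/\min_{\mathcal S_k}|\alpha|<\infty$, then $(\mathcal S_k)$ is light.*

(d) *If (W) holds, then for each $r>0$ there is $L$ with*

$$\ell(\alpha)\le r|P|+L\deg\alpha\qquad(\alpha\in\mathcal A). \tag{4}$$

**Proof.** For (a), add the weights. For (b), add $\deg\alpha\sum_{k\le j<k_0}2^j$ to $w_k$. For (c), take $w_k=|\alpha|\sum_{j\ge\max(k,k_0)}2^j/\min_{\mathcal S_j}|\alpha'|$ with $k_0$ large, and use (b). For (d), note that $\ell(\alpha)-1\le\sum_{2^k\le\ell(\alpha)}2^k\le w_0(\alpha)$. ∎

Brjuno's $\omega$ condition is $\sum_j2^{-j}\ell^*(2^j)<\infty$. By exchanging two summations, it is equivalent to $\sum_k2^k/\min_{\mathcal R_k}|\alpha|<\infty$, so it implies (W).

The arithmetical assumption of [6] contains the $\omega$ condition, by its items 1, 2 and 5. It is written there for $Q\in\mathbb N^n$, which corresponds to $\mathcal A_{\log}$. For non logarithmic fields the divisors with some $Q_j=-1$ also occur, and must be included in either condition.

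A *chain* consists of indices $\beta_i\in\mathcal A_{\log}$ and finite intervals of integers $I_1<I_2<\cdots$ such that $2^{\max I_i}\le\ell_i:=\ell(\beta_i)$. We identify it with the sequence $(\mathcal S_k)$, where $\mathcal S_k$ is the set of positive multiples of $\beta_i$ if $k\in I_i$, and is empty for the other $k$. Let $\mathbf 1=(1,\dots,1)$.

**Lemma 2.** *Let $K_1\supset K_2\supset\cdots$ be subsets of $\mathbb R^d\times\mathbb R^n$, all containing a point $(0,-L\mathbf 1)$, and let $H_i(\alpha)=\sup_{x\in K_i}\langle\alpha,x\rangle$. Suppose that $H_1(\alpha)\le r|P|+L'\deg\alpha$ on $\mathcal A$, and that*

$$H_{i+1}(\beta_i)\le H_i(\beta_i)-\ell_i/4\quad\text{for all }i.$$

*Then the chain is $8r$-light.*

**Proof.** The functions $8(H_i+L\deg)$ form a nonincreasing sequence of weights. From $i$ to $i+1$, they decrease on the multiples of $\beta_i$ by at least $2\ell_i\ge\sum_{k\in I_i}2^k$. Interpolate linearly during $I_i$, with steps proportional to $2^k$. ∎

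## 4. Formal normal form

Assume (4). Dividing the non resonant coefficients of a homogeneous field by their divisors then costs an arbitrarily small loss in the width of the strip. The usual induction on the degree therefore produces a formal normal form. In particular, condition $A$ holds when $\mathcal A$ contains no resonant index.

**Lemma 3.**

(a) *If $F$ satisfies condition $A$, and a change of variables brings $F$ to a resonant field $S+B$ up to degree $m$, then $T^mB$ is of type $A$.*

(b) *If there is no resonance and $F$ is logarithmic, every holomorphic linearization of $F$ preserves the hyperplanes $Y_j=0$.*

**Proof.** (a) Up to degree $m$, some product $\exp v_1\circ\dots\circ\exp v_m$ pulls $S+A$ back to $S+B$. By (3), a resonant field $v$ commutes with $c\cdot D$ for $c\in\mathfrak g$. So $\exp v$ preserves the form $S+A$.

Suppose that $v_1,\dots,v_{i-1}$ are resonant. Comparing the terms of degree $i$ shows that $[v_i,S]$ is resonant. Hence it vanishes, and $v_i$ is resonant. The conclusion follows by induction.

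(b) By the same induction, $[v_i,S]$ is logarithmic, and therefore so is $v_i$. ∎

## 5. Analytic normal form

### 5.1. Preliminary observations

**Lemma 4.** *Under (W), for each $r$ the weights can be chosen so that $w_0$ is bounded on the set of resonant indices.*

**Proof.** Let $\mathcal M=\{\rho\in\mathbb Z^d\times\mathbb N^n:\delta(\rho)=0\}$, and let $\Gamma$ be the group it generates. Let $J$ be the set of $j$ such that $Q_j>0$ for some element of $\mathcal M$. Choose $\rho_0\in\mathcal M$ with $Q_j\ge1$ for all $j\in J$. Put $\mathcal A^+=\{\alpha\in\mathcal A:Q_j\ge0\text{ for }j\in J\}$ and

$$\tilde w_k(\alpha)=\inf\{w_k(\alpha'):\ \alpha'\in\mathcal A^+\cap(\alpha+\Gamma)\}.$$

The set on the right contains $w_k(\alpha+\rho_0)$. So $\tilde w_0$ has the required upper bound, with a larger $L$.

Elements of $\Gamma$ have $Q_j=0$ for $j\notin J$. Thus, if $\alpha_1,\alpha_2,\alpha_1+\alpha_2\in\mathcal A$, the sum of representatives of $\alpha_1$ and $\alpha_2$ in $\mathcal A^+$ lies in $\mathcal A^+$. So $\tilde w_k$ is a weight. As $\delta$ is constant on classes modulo $\Gamma$, we still have $\tilde w_{k+1}\le\tilde w_k-2^k\mathbf 1_{\mathcal R_k}$.

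It remains to see that the resonant indices form finitely many classes. If $\alpha$ is resonant, then for some $j$ the vector $\alpha+e_{d+j}$ lies in $\mathbb Z^d\times\mathbb N^n$ and has divisor $\lambda_j$. By Dickson's lemma, the $Q$-parts of such vectors have finitely many minimal elements. Two such vectors with comparable $Q$-parts differ by an element of $\Gamma$. ∎

### 5.2. Proof of Theorem 1

#### 5.2.1. Sequences of parameters

Choose $r\le1$ such that $F$ is holomorphic for $|\operatorname{Im}X_l|<50r$ and $Y$ small. Take weights $w_k$ as in Lemma 4. For $t\ge1$, define $w(t)$ by linear interpolation between the values $w(2^k)=w_k$. Put

$$t_j=(3/2)^j,\qquad \sigma_j=r(1+2^{-j}),\qquad \varepsilon_j=\varepsilon e^{-20t_j},\qquad W_j=40\,w(t_j),$$

and $\|\cdot\|_j=\|\cdot\|_{W_j,\sigma_j}$. The $W_j$ are nonincreasing weights, and

$$W_{j+1}(\alpha)\le W_j(\alpha)-20t_j\qquad\text{if }\ell(\alpha)\ge t_{j+1}. \tag{5}$$

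In Sections 5 and 6, the constants $C$ depend only on $S$, $r$ and the weights, and $\varepsilon$ is small in terms of these data.

Fix a linear projection of $\mathbb C^N$ onto $\mathfrak g$. Applying it to the coefficients with resonant index in $\mathcal A_{\log}$, and discarding the others, defines a bounded projection $\Pi$ onto the fields of type $A$. Set $A_0=\Pi R$ and $R_0=R-A_0$.

The substitution $Y\mapsto\kappa Y$ multiplies $R_\alpha$ by $\kappa^{\deg\alpha}$. Moreover $W_0+\sigma_0|\alpha|\le42r|P|+C\deg\alpha$. Taking $\kappa$ small, we may thus assume that $\|A_0\|_0\le\varepsilon_0$ and $\|R_0\|_0\le\varepsilon_0$.

#### 5.2.2. Iteration step

Let $F_j=S+A_j+R_j$, with $A_j$ of type $A$ and $\Pi R_j=0$. Write

$$R_j=R_j'+R_j''+B_j,$$

where $B_j$ is the resonant part, $R''_j$ collects the indices with $\ell(\alpha)\ge t_{j+1}$, and $R_j'$ is the rest. Let $u_j$ be the solution of $[S+A_j,u_j]=R_j'$ given by Lemma 5 below. Then $F_{j+1}=e^{\mathrm{ad}_{u_j}}F_j$ is given by

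$$A_{j+1}=A_j+\Pi\mathcal Q_j,\qquad R_{j+1}=R_j''+B_j+(1-\Pi)\mathcal Q_j, \tag{6}$$

where

$$\mathcal Q_j=\sum_{p\ge1}\mathrm{ad}_{u_j}^p\Big(\frac{R_j}{p!}-\frac{R_j'}{(p+1)!}\Big).$$

Each step only divides by numbers of modulus at least $e^{-t_{j+1}}$. So all these objects are well defined as formal fields.

**Proposition 1.** *Under condition $A$, for all $j$,*

$$\|R_j\|_j\le\varepsilon_j,\qquad \|A_j\|_j\le\varepsilon,\qquad \|u_j\|_{j+1}+\|\mathcal Q_j\|_{j+1}\le C\varepsilon e^{-t_j}.$$

#### 5.2.3. Convergence of the algorithm

All the norms $\|\cdot\|_j$ dominate $\|\cdot\|_{0,r}$. This norm bounds the components of a field on $\{|\operatorname{Im}X_l|<r,\ |Y_l|<1\}$. Since $\sum_j\|u_j\|_{0,r}\le C\varepsilon$, the maps $\exp u_0\circ\dots\circ\exp u_j$ converge uniformly on a smaller neighborhood of $\mathbb T^d\times\{0\}$. Their limit is a holomorphic change of variables.

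Also $R_j\to0$, and $A_j$ converges to a holomorphic field $A_\infty$ of type $A$. The limit map therefore conjugates $F$ to $S+A_\infty$. The non resonant case follows from Section 4. ∎

## 6. Proof of Proposition 1

### 6.1. Homological equation

**Lemma 5.** *Let $A$ be of type $A$, and let $v$ only have indices with $|\delta(\alpha)|\ge e^{-t}$, where $t\ge0$. The equation $[S+A,u]=v$ has a solution such that $T^mu$ depends only on $T^mv$ and $T^{m-1}A$. If $\|A\|_{w,\sigma}$ is smaller than a constant depending only on $S$, then for $0<\eta\le\min(1,\sigma)$,*

$$\|u\|_{w,\sigma-\eta}\le C\eta^{-1}e^{2t}\|v\|_{w,\sigma}.$$

**Proof.** The equation splits according to the value of the divisor. On fields all of whose indices $\alpha$ have the same divisor $\delta$, we have $[S+A,\cdot\,]=\mathcal D-\mathcal N$. Here $\mathcal D$ is multiplication by $\delta(1+h)$, with

$$h=\sum_\rho z^\rho\,\frac{\langle\alpha,A_\rho\rangle}{\delta},\qquad \mathcal Nu=\sum_\rho u(z^\rho)\,A_\rho\cdot D .$$

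By (3), $h$ depends only on $\delta$, and $\|h\|_{w,\sigma}\le C\|A\|_{w,\sigma}\le1/2$. The operator $\mathcal N$ commutes with multiplication by functions. By (3) again, $\mathcal N^2=0$. Thus

$$u=\mathcal D^{-1}v+\mathcal D^{-2}\mathcal Nv$$

is a solution. Finally, $\|\mathcal Nv\|_{w,\sigma-\eta}\le\eta^{-1}\|A\|_{w,\sigma}\|v\|_{w,\sigma}$. The estimates add up over the values of $\delta$, since the norms are $\ell^1$ norms. ∎

### 6.2. The non resonant part

We prove by induction on $m$ that

$$\|T^mR_j\|_j\le\varepsilon_j,\qquad\|T^mA_j\|_j\le\varepsilon\qquad\text{for all }j.$$

The case $m=0$ is trivial. Assume the statement for $m-1$.

All fields involved have degree at least one, so $T^m\mathcal Q_j$ depends only on $T^{m-1}u_j$ and $T^{m-1}R_j$. Apply Lemma 5 and then (2), both with $\eta=(\sigma_j-\sigma_{j+1})/2$. This gives

$$\|T^m\mathcal Q_j\|_{j+1}\le C4^je^{3t_j}\varepsilon_j^2\le C\varepsilon^2e^{-36t_j}. \tag{7}$$

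The bound on $T^mA_j$ follows by summation.

Let $x_j$ be the norm $\|\cdot\|_j$ of the non resonant part of $T^mR_j$. By (5), (6) and (7),

$$x_{j+1}\le e^{-20t_j}x_j+C\varepsilon^2e^{-36t_j}.$$

Since $x_0\le\varepsilon_0$ and $\varepsilon_{j+1}=\varepsilon e^{-30t_j}$, we get $x_j\le\varepsilon_j/2$ for $j\ge1$. Lemma 5 then gives $\|T^mu_j\|_{j+1}\le C\varepsilon e^{-t_j}$.

### 6.3. The resonant part

By (6), $B_{j+1}-B_j$ is the resonant part of $(1-\Pi)\mathcal Q_j$. So $T^mB_j$ converges, in the norm $\|\cdot\|_{0,r}$, to a field $B_\infty$ with $\Pi B_\infty=0$.

Apply the argument of Section 5.2.3 to the fields $T^mu_j$. It produces a holomorphic change of variables bringing $F$ to $S+\lim T^mA_j+B_\infty$ up to degree $m$. By Lemma 3(a), $B_\infty$ is of type $A$, and so $B_\infty=0$.

We can therefore compute $T^mB_j$ from the later steps as well as from the earlier ones. Let $j\ge1$, and assume by induction on $j$ that $\|T^mB_{j-1}\|_{j-1}\le\varepsilon_{j-1}$. We split the indices $\rho$ of $T^mB_j$ in two sets.

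*Low frequencies: $r2^{-j}|\rho|\le10t_j$.* By Lemma 4, $W_j(\rho)+\sigma_j|\rho|\le C+10t_j+r|\rho|$. Use $T^mB_j=-\sum_{i\ge j}T^m(B_{i+1}-B_i)$ and (7). The contribution to $\|T^mB_j\|_j$ is at most

$$Ce^{10t_j}\sum_{i\ge j}\varepsilon^2e^{-36t_i}\le\varepsilon_j/4 .$$

*High frequencies: $r2^{-j}|\rho|>10t_j$.* Use $B_j=B_{j-1}+(B_j-B_{j-1})$ and $\sigma_{j-1}-\sigma_j=r2^{-j}$. The contribution is at most

$$e^{-10t_j}\varepsilon_{j-1}+C\varepsilon^2e^{-36t_{j-1}}=e^{-10t_j/3}\varepsilon_j+C\varepsilon^2e^{-24t_j}\le\varepsilon_j/4 .$$

Thus $\|T^mR_j\|_j\le\varepsilon_j$, which closes both inductions. Letting $m\to\infty$ proves Proposition 1. ∎

## 7. Proof of Theorem 2

Part 2 follows from part 1, Lemma 1 and Theorem 1. To prove part 1, take $\mathcal A=\mathcal A_{\log}$, and assume that every logarithmic system is linearizable. By Lemma 3(b), for every logarithmic $F$ there are functions $\psi_j$, holomorphic near $\mathbb T^d\times\{0\}$, such that

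$$F(\ln z_j+\psi_j)=\mu_j\qquad(1\le j\le N). \tag{8}$$

### 7.1. Preliminary observations

We first show, by a Cremer-type argument, that (4) holds. Otherwise there are $r>0$ and distinct indices $\alpha_k=(P_k,Q_k)$ with $\ell(\alpha_k)\ge r|P_k|+k\deg\alpha_k$. Let

$$h=\sum_{k\ge1}2^{-k}e^{-r|P_k|}z^{\alpha_k},\qquad F=\frac{S}{1+h}.$$

Then (8) reads $S(\psi_j)=\mu_jh$. If $\mu_j\ne0$, the coefficient of $z^{\alpha_k}$ in $\psi_j$ has modulus at least $|\mu_j|2^{-k}e^{k\deg\alpha_k}$. This contradicts the Cauchy estimates. So (4) holds, and in particular $\ell(\alpha)\le C|\alpha|$.

By Lemma 1, we may remove from $\mathcal R'_k$ the indices of length at least $4^k$. If anything remains, it consists of multiples of one primitive index $\beta$, and $\beta$ itself remains. Since $m_k$ is nondecreasing, $\beta$ also remains at every later step $k'$ with $2^{k'}\le\ell(\beta)$.

It is therefore enough to prove the lightness of an infinite chain such that

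$$\max I_i=\lfloor\log_2\ell_i\rfloor,\qquad |\beta_i|\le\ell_i^2.$$

For such a chain, $\ell_i$ increases and $\ell_{i+2}\ge2\ell_i$. Among $\beta_i,\beta_{i+2},\dots,\beta_{i+2N}$, some $\beta_{i'}$ is a linear combination of the following ones. Cramer's rule gives

$$e^{-\ell_{i'}}\le C\ell_{i+2N}^{2N}\,e^{-2\ell_{i'}}.$$

Hence $\ell_{i+2N}\ge\ell_i^{20}$ for large $i$.

By Lemma 1(a), we may split the chain into finitely many subchains. By Lemma 1(b), once $r>0$ is fixed we may drop finitely many terms. So, writing $q_i=\deg\beta_i$, we may assume that $\ell_1$ is as large as we wish, that

$$\ell_{i+1}\ge\ell_i^{20},\qquad \ell_i/C\le|\beta_i|\le\ell_i^2,$$

and that one of the following holds:

- **(I)** $q_i\ge|\beta_i|^{1/2}$ for all $i$;
- **(II)** $q_i<|\beta_i|^{1/2}$ for all $i$.

### 7.2. Sequences of parameters

Let $K_1=[-r,r]^d\times(-\infty,0]^n$. With $H_i$ the support function of $K_i$, define inductively

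$$\ln c_i=\tfrac12\ell_i-H_i(\beta_i),\qquad s_i=c_iz^{\beta_i},\qquad K_{i+1}=\{x\in K_i:\ c_ie^{\langle\beta_i,x\rangle}\le30\}.$$

Then $H_{i+1}(\beta_i)\le H_i(\beta_i)-\ell_i/4$. By Lemma 2, the chain is $8r$-light provided

$$\sup_i\ q_i^{-1}\ln c_i<\infty. \tag{9}$$

It remains to prove (9).

Since $q_i\ge1$, the set $K_{i+1}$ contains $K_i-\frac12\ell_i(0,\mathbf 1)$. So $K_i\supset K_1-\ell_{i-1}(0,\mathbf 1)$, where $\ell_0=0$. Writing $\beta_i=(P_i,Q_i)$, we obtain

$$\ln c_i\le\tfrac12\ell_i-r|P_i|+\ell_{i-1}q_i. \tag{10}$$

In case (II), $\ell_{i-1}q_i=o(|P_i|)$. By (4), the right-hand side of (10) is negative for large $i$, and (9) holds.

From now on we are in case (I). Then $q_1$ is large and $q_{i+1}\ge q_i^4$. With $q_0=1$, we have

$$q_{i-1}\sum_{l\ge i}q_l^{-1}\le10^{-3}\,2^{-i}\qquad(i\ge1). \tag{11}$$

For $0\le\lambda\le1$, let $\Omega_i^\lambda\subset\mathbb C^N$ be the bounded pseudoconvex open set defined by

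$$\big|\ln|z_j|\big|<\tfrac{1+\lambda}2\,r\ \ (j\le d),\qquad |Y_j|<\tfrac{1+\lambda}2,\qquad |s_l|<15(1+\lambda)\ \ (l<i).$$

On $\Omega_i^1$ we have $|s_i|\le e^{\ell_i/2}$.

### 7.3. Iteration step

Let $E=\sum_jY_j\partial_{Y_j}$. For holomorphic functions $G$ and $a$, put

$$F_G=S+GE,\qquad \Phi_a(X,Y)=(X,e^{a(X,Y)}Y).$$

Then $\Phi_a\circ\Phi_f=\Phi_{f+a\circ\Phi_f}$. The map $\Phi_a$ sends $F_G$ to $F_{G'}$ if and only if

$$G+F_G(a)=G'\circ\Phi_a. \tag{12}$$

The model at step $i$ is

$$M_i=S+\frac{\delta(\beta_i)}{q_i}\,s_iE.$$

Let $\mathcal G_i$ be the set of functions holomorphic on $\Omega_i^{1-2^{-i}}$, vanishing on $Y=0$, and bounded by $e^{-\ell_i/4}$.

**Proposition 2.** *For every $G'\in\mathcal G_{i+1}$ there are $G\in\mathcal G_i$ and holomorphic functions $u$, $b$, bounded by $1/q_i$, such that:*

- *$\Phi_u$ sends $F_{G'}$ to $F_G$ on $\Omega_i^0\cap\{|s_i|<1/4\}$;*
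- *$\Phi_b$ sends $M_i$ to $F_G$ on $\Omega_i^0\cap\{|s_i+1|<1/4\}$.*

### 7.4. Convergence of the algorithm

Start from $G_{i_0}=0$ and apply Proposition 2 down to $i=1$. Let $i_0\to\infty$, and use Montel's theorem and a diagonal extraction. We obtain $G_i\in\mathcal G_i$, $u_i$ and $b_i$ satisfying the conclusions of the proposition for all $i$, with $G=G_i$ and $G'=G_{i+1}$.

The field $F_{G_1}$ is a logarithmic system (1). By (8), there is a function $\psi$, holomorphic near $\mathbb T^d\times\{0\}$, with $G_1+F_{G_1}(\psi)=0$.

Suppose that (9) fails, and put $L_i=q_i^{-1}\ln(10c_i)$. There are indices $k$ with $L_k$ arbitrarily large and $L_k>L_i$ for all $i<k$. For such a $k$, let

$$\mathcal T=\{z:\ |z_j|=1\ (j\le d),\quad |Y_j|=10^{1/q_k}e^{-L_k}\ (j\le n),\quad s_k(z)=-1\}.$$

This is an orbit of the compact group $\{\zeta\in(S^1)^N:\zeta^{\beta_k}=1\}$. On it, $|s_i|\le1/8$ for $i<k$. By (11), the composition

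$$\Phi_\theta=\Phi_{u_1}\circ\dots\circ\Phi_{u_{k-1}}\circ\Phi_{b_k}$$

is defined near $\mathcal T$, and $|\theta|\le1$. It sends $M_k$ to $F_{G_1}$. For $L_k$ large, $\Phi_\theta(\mathcal T)$ lies in the domain of $\psi$. By (12),

$$\frac{\delta(\beta_k)}{q_k}\,s_k+M_k(\theta+\psi\circ\Phi_\theta)=0\qquad\text{near }\mathcal T.$$

Along $\mathcal T$, the field $M_k$ equals $S-\delta(\beta_k)q_k^{-1}E$. This is a diagonal field annihilating $z^{\beta_k}$, hence a complex combination of generators of the group. The derivative of a holomorphic function along it has zero mean on $\mathcal T$. Averaging over $\mathcal T$ gives $\delta(\beta_k)=0$, a contradiction. Thus (9) holds, and Theorem 2 is proved. ∎

## 8. Proof of Proposition 2

### 8.1. Choice of the parameters

We drop the index $i$ from $s_i,q_i,\ell_i,M_i$, and put $\delta=\delta(\beta_i)$ and $\mathcal K=e^{\ell^4}$. We call a quantity *negligible* if it is at most $\mathcal K^Ce^{-\ell_{i+1}/4}$, with $C$ depending only on $N$, $r$ and $S$. Since $\ell_{i+1}\ge\ell^{20}$, such a quantity is smaller than any fixed power of $\mathcal K^{-1}$.

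For $0\le p\le10$, let $\Omega[p]=\Omega_i^\lambda$ and $\Omega'[p]=\Omega_{i+1}^\lambda$, where $\lambda=1-2^{-i}+2^{-i}p/20$. Thus $G'$ is defined on $\Omega'[10]$, and $G$ must be defined on $\Omega[0]$. Put

$$U[p]=\Omega[p]\cap\{\operatorname{Re}s>-\tfrac58-\tfrac p{80}\},\qquad V[p]=\Omega[p]\cap\{\operatorname{Re}s<-\tfrac38+\tfrac p{80}\},$$

and $Z[p]=U[p]\cap V[p]$.

By (10), the gradients of $s_1,\dots,s_i$ are at most $\mathcal K$ on $\Omega_1^1$. So, for each of these five families and for $p<p'$, the set of index $p'$ contains the Euclidean $(p'-p)\mathcal K^{-2}$-neighborhood of the set of index $p$.

In particular, when $p$ is lowered by one, the derivatives of a negligible holomorphic function $a$ are negligible. The map $\Phi_a$ is then injective, and its image contains the set obtained by lowering $p$ once more.

### 8.2. The model

We have $M(s)=\delta s(1+s)$. On $U[7]$, put

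$$\varphi=-q^{-1}\ln(1+s).$$

By (12), $\Phi_\varphi$ sends $M$ to $S$. It is a local biholomorphism, because $1+E(\varphi)=1/(1+s)$.

We have $|e^\varphi|\le4^{1/q}$, and $s\circ\Phi_\varphi=s/(1+s)$ has modulus at most $3$. By (11), $\Phi_\varphi$ maps $U[7]$ into $\Omega'[8]$. The pull-back of $F_{G'}$ is

$$M'=M+(1+s)\,(G'\circ\Phi_\varphi)\,E\qquad\text{on }U[7].$$

We shall glue $M'$ on $U$ to $M$ on $V$. On the overlap $Z[7]$, the function

$$\tau=\ln(-s)-\ln(1+s)$$

is single valued and satisfies $|\tau|<4$ and $M(\tau)=\delta$. This bounded time function removes the small divisors from the gluing problem.

### 8.3. Homological equation

Treat $\tau$ as an independent variable in the disk $|\tau|<4$. Consider the Banach algebra of series $h=\sum h_\gamma(\tau)z^\gamma$, indexed by $\gamma\in\mathbb Z^d\times\mathbb N^n$, with norm

$$\sum_\gamma\ \sup|h_\gamma|\ \sup_{\Omega'[8]}|z^\gamma|.$$

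The operator $S+\delta\partial_\tau$ has a right inverse $\mathcal J$ of norm at most $8/|\delta|$. Indeed, let $\kappa_\gamma=\delta(\gamma)/\delta$, and let $\tau_\gamma$ minimize $\operatorname{Re}(\kappa_\gamma\tau)$ on the closed disk. Set

$$(\mathcal Jh)_\gamma(\tau)=\delta^{-1}\int_{\tau_\gamma}^\tau e^{\kappa_\gamma(\tau'-\tau)}h_\gamma(\tau')\,d\tau' .$$

Along the segment of integration, the exponential has modulus at most $1$.

The Cauchy estimates give

$$|G'_\gamma|\sup_{\Omega'[8]}|z^\gamma|\le e^{-\ell_{i+1}/4}\,e^{-|\gamma|/\mathcal K^3}.$$

So the map $h\mapsto\mathcal J\big(\sum_\gamma G'_\gamma z^\gamma e^{(\deg\gamma)h}\big)$ is a contraction of the ball of radius $\mathcal K^{-3}/2$. Its fixed point $h$ is negligible, and

$$(S+\delta\partial_\tau)h=G'(X,e^hY).$$

On $Z[7]$, put $c(z)=h(\Phi_\varphi(z),\tau(z))$. Then $M(c)=G'\circ\Phi_{\varphi+c}$. By (12), $\Phi_{\varphi+c}$ sends $M$ to $F_{G'}$. The function

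$$f=c-q^{-1}\ln\big(1-s(e^{qc}-1)\big)$$

is negligible, and a direct computation gives $\Phi_\varphi\circ\Phi_f=\Phi_{\varphi+c}$. Hence $\Phi_f$ sends $M$ to $M'$ on $Z[6]$.

### 8.4. Splitting

We claim that there are negligible holomorphic functions $a$ on $U[4]$ and $b$ on $V[4]$ such that

$$f+a\circ\Phi_f=b\qquad\text{on }Z[3]. \tag{13}$$

We use Hörmander's theorem [9, Theorem 2.2.3]: on a bounded pseudoconvex open set, every $\bar\partial$-closed $(0,1)$-form $\xi\in L^2$ equals $\bar\partial v$ for some $v$ with $\|v\|_{L^2}\le C\|\xi\|_{L^2}$, where $C$ depends only on the diameter.

Let $\chi$ be a smooth function of $\operatorname{Re}s$, equal to $1$ for $\operatorname{Re}s\ge-0.4$ and to $0$ for $\operatorname{Re}s\le-0.6$. Put $p_j=5+2^{-j}$ and $f_0=f$.

Given $f_j$ on $Z[p_j]$, solve $\bar\partial v_j=f_j\bar\partial\chi$ on $\Omega[p_j]$, and set

$$a_j=(\chi-1)f_j-v_j\ \text{ on }U[p_j],\qquad b_j=\chi f_j-v_j\ \text{ on }V[p_j].$$

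These functions are holomorphic, and $b_j-a_j=f_j$. Lower $p_j$ by $2^{-j}/10$. On the resulting sets, the mean value and Cauchy inequalities bound $a_j$, $b_j$ and their first derivatives by $(2^j\mathcal K)^C\sup|f_j|$. On $Z[p_{j+1}]$, define

$$f_{j+1}=(a_j\circ\Phi_{f_j}-a_j)\circ\Phi_{b_j}^{-1}.$$

Then

$$\Phi_{f_{j+1}}\circ\Phi_{b_j}=\Phi_{a_j}\circ\Phi_{f_j},\qquad \sup|f_{j+1}|\le(2^j\mathcal K)^C\sup|f_j|^2.$$

As $f_0$ is negligible, the $f_j$ tend to zero superexponentially. At every step the displacements are thus much smaller than the margins, so the construction can be continued. The products $\Phi_{a_j}\circ\dots\circ\Phi_{a_0}$ and $\Phi_{b_j}\circ\dots\circ\Phi_{b_0}$ converge on $U[4]$ and $V[4]$ to maps $\Phi_a$ and $\Phi_b$ satisfying (13).

The points with $Y=0$ lie in $U$. So we may subtract $a(X,0)$ from both $a$ and $b$. This preserves (13), and makes $a$ vanish on $Y=0$.

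### 8.5. Change of variables

By (13), $\Phi_a\circ\Phi_f=\Phi_b$. Therefore the fields $(\Phi_a)_*M'$ on $U[1]$ and $(\Phi_b)_*M$ on $V[1]$ agree on $Z[1]$. Together they define a holomorphic field $F_G$ on $\Omega[1]$.

By (12), $G$ vanishes on $Y=0$, and $|G|$ is at most $|\delta|\sup|s|\le e^{-\ell/2}$ plus a negligible term. Hence $G\in\mathcal G_i$. The map $\Phi_b$ has the required property.

Finally, on $\{|s|<1/4\}$ the map $\Phi_\varphi$ has the right inverse $\Phi_{\varphi'}$, where $\varphi'=-q^{-1}\ln(1-s)$. It maps $\Omega_i^0\cap\{|s|<1/4\}$ into $U[0]$, and $|\varphi'|\le q^{-1}\ln\frac43$. Take $\Phi_u=\Phi_a\circ\Phi_{\varphi'}$. ∎

## 9. Proof of Theorem 3

We take $\mu=i\nu$ with $\nu\in\mathbb R^N$. Call $\nu$ *diophantine* if $|\langle\alpha,\nu\rangle|\ge c|\alpha|^{-N}$ for some $c\in(0,1]$ and all $\alpha\in\mathbb Z^N\setminus\{0\}$. Almost every vector is diophantine.

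### 9.1. Construction of the frequencies

**Lemma 6.** *Let $\nu$ be diophantine and $\xi>0$. Let $\theta\perp\nu$ have positive coordinates of sum $1$. There is $m$ such that, for every large prime $p$, one can find a primitive $\beta\in\mathbb N^N$ and a diophantine $\nu^*$ with*

$$|\beta|=p,\qquad|\beta-p\theta|\le N,\qquad|\nu^*-\nu|=O(1/p),\qquad\big|\ln|\langle\beta,\nu^*\rangle|+\xi p\big|<1,$$

*and $|\langle\alpha,\nu^*\rangle|>e^{-\sqrt{|\alpha|}}$ for all $\alpha\notin\mathbb Z\beta$ with $|\alpha|\ge m$.*

**Proof.** Round $p\theta$ to a vector $\beta$ of length $p$. It is primitive because $p$ is prime. The hyperplane $\beta^\perp$ contains a ball $\Delta$ of radius $1/p$ at distance $O(1/p)$ from $\nu$. On $\Delta$, we have $|\langle\alpha,\cdot\rangle|\ge\frac c2|\alpha|^{-N}$ for $0<|\alpha|\le p^{1/(N+2)}$.

If $\alpha\notin\mathbb Z\beta$, its projection on $\beta^\perp$ has Euclidean length at least $1/p$. With $\tau=4N+7$, the proportion of $\Delta$ where $|\langle\alpha,\cdot\rangle|<|\alpha|^{-\tau}$ is thus $O(p^2|\alpha|^{-\tau})$. The sum of these proportions over $|\alpha|>p^{1/(N+2)}$ tends to $0$. So some $\nu'\in\Delta$ satisfies $|\langle\alpha,\nu'\rangle|\ge\frac c2|\alpha|^{-\tau}$ for all $\alpha\notin\mathbb Z\beta$.

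Consider the ball of $\mathbb R^N$ with center $\nu'+e^{-\xi p}\beta/|\beta|_2^2$ and radius $e^{-\xi p}/(10p)$. The condition on $\langle\beta,\cdot\rangle$ holds throughout this ball. So does the last inequality for $m\le|\alpha|\le p^3$, if $m$ is large in terms of $c$. The longer $\alpha$ exclude a proportion

$$O\Big(pe^{\xi p}\sum_{|\alpha|>p^3}e^{-\sqrt{|\alpha|}}\Big)=o(1)$$

of the ball. Choose a diophantine $\nu^*$ in what is left. ∎

For $\nu$ near $(1,\dots,1,1-N)$ and $0\le\sigma\le1/(2N)$, let

$$\theta(\sigma,\nu)=\tfrac1N\mathbf 1+\sigma(e_1-e_2)+c\,(e_N-e_{N-1}),$$

where $c$ is determined by $\theta\perp\nu$. This vector is Lipschitz in $\nu$, and its coordinates exceed $1/(3N)$. Since $N\ge3$, its first coordinate is $1/N+\sigma$.

Divide the integers $i\ge1$ into consecutive blocks, numbered $j=2,3,\dots$, the block $j$ having $j$ elements. In block $j$ put $\xi_i=1/(j^2\ln j)$, so that $\sum_i\xi_i=\infty$. For $S_+$, let $\sigma_i$ run through $1/(2Nj),\dots,j/(2Nj)$ in block $j$. For $S_-$, let $\sigma_i=0$.

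In both cases, start from a diophantine $\nu_0$ near $(1,\dots,1,1-N)$. Apply Lemma 6 repeatedly, with $\nu=\nu_{i-1}$, $\theta=\theta(\sigma_i,\nu_{i-1})$ and $\xi=\xi_i$, using the same primes $p_i$ in both constructions. Let the $p_i$ grow so fast that:

- $\sum_i|\nu_i-\nu_{i-1}|$ is small;
- each step preserves the inequalities already obtained for $\beta_1,\dots,\beta_{i-1}$, and for the finitely many other $\alpha$ of length below the current $m$;
- $\xi_ip_i\ge p_{i-1}^2+1$.

The limits $\nu=\lim\nu_i$ define $S_\pm$. In both cases,

$$|\ell_i-\xi_ip_i|\le1,\qquad |\delta(\alpha)|\ge e^{-\sqrt{|\alpha|}}\ \text{ for all long enough }\alpha\notin\textstyle\bigcup_i\mathbb Z\beta_i .$$

In particular there is no resonance, and $\ell^*_\pm(m)=\max_{p_i\le m}\xi_ip_i+O(\sqrt m)$.

Put $k_i=\lfloor\log_2\ell_i\rfloor$. The $\omega$ condition fails because $\sum_i2^{k_i}/p_i=\infty$. Since $p_i\ge\ell_{i-1}^2$, for large $k$ every index of $\mathcal R_k$ of length less than $4^k$ is a multiple of $\beta_i$, where $k_{i-1}<k\le k_i$. Hence $m_k\ge4^k$. By Lemma 1, (W) holds as soon as the chain $(\beta_i)$, with $I_i=(k_{i-1},k_i]$, is light.

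### 9.2. The field $S_+$

Fix $r>0$, and discard the blocks before some large $j_0$. Let

$$\rho_{j_0}=r,\qquad\rho_{j+1}=\rho_j-\frac{2\sqrt N}{j^2\ln j},$$

so that $\rho_j\ge r/2$ for all $j\geq j_0$. At the beginning of block $j$, let $K_i$ be the Euclidean ball of radius $\rho_j$ centered at $0$. At step $i$, intersect $K_i$ with the half-space

$$\langle\beta_i,x\rangle\le\rho_j|\beta_i|_2-\ell_i.$$

The removed cap has depth at most $\rho_j-\rho_{j+1}$. At the end of the block, we can therefore pass to the ball of radius $\rho_{j+1}$.

The caps of block $j$ have angular radius $o(1/j)$, whereas their directions make angles at least $c/j$. So no cut removes the tip of another cap of the same block, and $H_i(\beta_i)=\rho_j|\beta_i|_2$. Thus $H_{i+1}(\beta_i)\le H_i(\beta_i)-\ell_i$.

By Lemma 2, (W) holds for $\mathcal A_{\rm all}$. By Theorem 1, every perturbation of $S_+$ is linearizable.

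### 9.3. The field $S_-$

Here the directions $\theta_i=\beta_i/p_i$ have bounded variation. So the numbers

$$\eta_i=4N|\theta_{i+1}-\theta_i|+1/p_i$$

are summable. For large $i$, write $\beta_{i+1}=n_i\beta_i+\gamma_i$ with $n_i=\lfloor(1-\eta_i)p_{i+1}/p_i\rfloor$. Then $\gamma_i$ has positive coordinates, and $|\gamma_i|\le\eta_ip_{i+1}+p_i$.

Suppose that (W) holds for $\mathcal A_{\log}$, with weights $w_k$, and put $y_i=w_{k_i+1}(\beta_i)/p_i\ge0$. Subadditivity and the decrease of the weights give

$$w_{k_{i+1}+1}(\beta_{i+1})\le n_i\,w_{k_i+1}(\beta_i)+C|\gamma_i|-\tfrac12\ell_{i+1}.$$

Hence

$$y_{i+1}\le y_i+C\Big(\eta_i+\frac{p_i}{p_{i+1}}\Big)-\frac{\ell_{i+1}}{2p_{i+1}}.$$

Since $\sum\xi_i=\infty$, this forces $y_i\to-\infty$, which is absurd. So (W) fails. As $m_k\ge4^k$, Theorem 2 provides a perturbation of $S_-$ that is not linearizable. ∎
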